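\documentclass[reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=6in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\epsilon}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{A universal limit law for directed polymers\\ with slightly more than two moments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

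\begin{abstract}
The directed polymer in $1+1$ dimensions is expected to leave the Tracy-Widom class when the tail exponent $\mu$ of its weights is below $5$. For $\mu<2$ the limit law of the free energy is given by a variational problem over Poisson points. For $\mu>2$ that problem has an infinite value. We show that it can be renormalized for all $\mu$ in an interval $(2,\mu_1)$, and that the result is a new self-similar random field with an explicit power-law tail. It gives the limit law of the lattice polymer at inverse temperature $N^{-\alpha}$, for each $\alpha\in(0,3/4)$ and $\mu$ close enough to $2$. It also gives the limit law of the continuum polymer in Poisson noise at every fixed temperature. The construction and the continuum result hold in every dimension $d+1$, with $\mu$ slightly above $d+1$. The main tool is a perturbation theorem that requires no matching of moments.
\end{abstract}

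\tableofcontents

\section{Introduction}

In 1990--1991 Zhang \cite{Zh} and Krug \cite{Kr} argued that noise with a power-law tail can take a growing interface out of the Kardar-Parisi-Zhang (KPZ) universality class. For directed polymers the prediction concerns the free energy
\begin{equation}\label{F}
F(\beta,N)=\log\sum_{\mathbf x}\exp\Big(\beta\sum_{v\in\mathbf x}\xi_v\Big),
\end{equation}
where $\mathbf x$ runs over the up-right lattice paths from $(0,0)$ to $(N,N)$, and the weights are independent and identically distributed (iid) with $\Prob(\xi>y)\sim y^{-\mu}$. According to Biroli, Bouchaud and Potters \cite{BBP}, the fluctuations are Tracy-Widom when $\mu>5$, and have the larger order $N^{3/(2\mu-1)}$ when $2<\mu<5$. Dey and Zygouras \cite{DZ} extended this picture to the intermediate disorder regime $\beta=N^{-\alpha}$. They noted that there was no concrete guess for the law that replaces Tracy-Widom; see \cite{GLBR} for simulations.

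Much is known on the light-tailed side. Krishnan and Quastel \cite{KQ} proved Tracy-Widom fluctuations in intermediate disorder for the log-gamma polymer and for weights that match enough of its moments. Ransford \cite{Ra} treated general weights in part of that regime. Recent preprints of Armstrong and of Bou-Rabee, Yang and Zhang, described in \cite{KSZ}, report convergence of planar percolation models to the directed landscape \cite{DOV}.

On the heavy-tailed side we know of limit laws in two situations: 1) For $\mu<2$, a few of the largest weights carry almost all the energy, and the limit is a variational problem over a Poisson process \cite{HM,AL,BT}. 2) For $\mu>2$, when $\beta$ is so small that the path is diffusive, the limit is Gaussian \cite{DZ}. At $\mu=2$ the order of growth of the last-passage time is known \cite{GGN,BSV}.

The case $\mu>2$ in strong disorder differs from both. Weights of every size contribute to the free energy in proportion to $N$, and the smallest contribute the most. They also determine the price that the path pays to reach slightly larger weights, which determine the price of still larger ones, and so on. A universal limit can exist only if the microscopic details are forgotten along this cascade.

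We prove that they are forgotten when $\mu$ is close enough to $2$. The Poisson variational problem then converges after a multiple of the time is subtracted (Theorem \ref{thm:limit}), and the limit describes the fluctuations of \eqref{F} in intermediate disorder (Theorem \ref{thm:lattice}). The argument uses neither exact formulas nor planarity. It therefore also yields a limit law at fixed temperature for a continuum polymer in any dimension (Theorem \ref{thm:continuum}). We do not reach the whole interval $2<\mu<5$; see Remark \ref{rem:range}.

\section{Main Results}

Fix the spatial dimension $d\ge1$ and $\mu>d+1$, and put
\[
\chi=\frac{d+2}{2\mu-d}<1,\qquad \zeta=\frac{1+\chi}2 .
\]
Let $\Pi$ be the Poisson process of points $(t,x)\in\R\times\R^d$ with weights $w>0$ and intensity $dt\,dx\,\mu w^{-1-\mu}dw$. Its law is invariant under the \emph{shears} $(t,x)\mapsto(t,x+b+vt)$ and under the scaling
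\begin{equation}\label{scaling}
(t,x,w)\mapsto(t/n,\ x/n^\zeta,\ w/n^\chi).
\end{equation}
Throughout, $p=(s,x)$ and $q=(t,y)$ with $s<t$, and $e(p,q)=|y-x|^2/(2(t-s))$ is the kinetic energy. A \emph{chain} is a finite sequence of points with increasing times. For $\delta>0$ let
\[
L_\delta(p,q)=\sup\Big\{\sum_{i=1}^k w_i-\sum_{i=0}^k e(p_i,p_{i+1})\Big\},\qquad p_0=p,\quad p_{k+1}=q,
\]
where the supremum is over chains $p_1,\dots,p_k$, $k\ge0$, of points of $\Pi$ with weights $w_i>\delta$ and times in $(s,t)$. With light-tailed weights, this is the action of the Burgers equation with Poisson forcing \cite{BCK}.

\begin{theorem}\label{thm:limit}
There is $\mu_d>d+1$ with the following property. For each $\mu\in(d+1,\mu_d)$ there is $c_\mu\in(0,\infty)$ such that
\[
\cL_\mu(p,q)=\lim_{\delta\searrow0}\Big[L_\delta(p,q)-c_\mu\,\delta^{1-1/\chi}(t-s)\Big]
\]
exists in probability for all $p,q$. The variable $\cL_\mu^*=\cL_\mu((0,0),(1,0))$ satisfies, as $y\to\infty$,
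\begin{equation}\label{tail}
\Prob(\cL_\mu^*>y)\sim(2\pi)^{d/2}\,\frac{\Gamma(\mu-d/2)}{\Gamma(\mu)}\,\frac{\Gamma(1+d/2)^2}{\Gamma(2+d)}\;y^{d/2-\mu}.
\end{equation}
\end{theorem}

By its definition, $\cL_\mu$ is a function of $\Pi$, is independent over disjoint time intervals, and is self-similar under \eqref{scaling}. By \eqref{tail}, the laws of the $\cL_\mu^*$ are distinct from one another and from the Tracy-Widom law.

Our main result is that these laws govern the lattice polymer.

\begin{theorem}\label{thm:lattice}
Let $d=1$. There is an absolute constant $C_*$ such that the following holds. Let the weights in \eqref{F} be nonnegative with $\Prob(\xi>y)\sim y^{-\mu}$, $\mu>2$, and let $\beta_N=N^{-\alpha}$ with
\[
C_*(\mu-2)<\alpha<\frac3{2\mu}.
\]
Then there are constants $a_N$ such that
\[
\frac{F(\beta_N,N)-a_N}{(2\beta_N^{2\mu}N^3)^{1/(2\mu-1)}}\ \Longrightarrow\ \cL_\mu^*.
\]
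\end{theorem}

Every $\alpha\in(0,3/4)$ is covered once $\mu$ is close enough to $2$. The upper bound on $\alpha$ is sharp, since the fluctuations are Gaussian for $\alpha\ge3/(2\mu)$ \cite{DZ}. The scale has the exponent $(3-2\mu\alpha)/(2\mu-1)$ predicted in \cite{DZ}.

Fixed temperatures can be treated in the continuum. Take a Poisson process of unit intensity on $\R\times\R^d$ with iid marks $\xi_i\ge0$. Let $g(p,q)=(2\pi(t-s))^{-d/2}e^{-e(p,q)}$ and
\begin{equation}\label{Z}
Z(p,q)=\sum_{\text{chains}}\ \prod_{i=1}^k\lambda_i\prod_{i=0}^kg(p_i,p_{i+1}),\qquad \lambda_i=e^{\beta\xi_i}-1 .
\end{equation}
This is the polymer in L\'evy noise of Berger and Lacoin \cite{BL}, in the compound Poisson case.

\begin{theorem}\label{thm:continuum}
Let $d\ge1$, $\mu\in(d+1,\mu_d)$ and $\Prob(\xi>y)\sim y^{-\mu}$. Fix any $\beta>0$ and put $H_N=(\beta^{2\mu}N^{d+2})^{1/(2\mu-d)}$. There are constants $a_N$ such that, in the sense of finite-dimensional distributions,
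\[
\frac{\log Z\big((Ns,\sqrt{NH_N}\,x),(Nt,\sqrt{NH_N}\,y)\big)-a_N(t-s)}{H_N}\ \Longrightarrow\ \cL_\mu((s,x),(t,y)).
\]
\end{theorem}

All three theorems come from a statement about perturbations of $L_1$. Call the time intervals $[j-1,j]$, $j\in\mathbb Z$, \emph{blocks}.

\begin{define}[Background]
A \emph{background} is a random function $B(p,q)$, defined when $s$ and $t$ lie in a common block and upper semicontinuous in $x,y$. We require that it be independent of the Poisson points, iid over blocks, and invariant in law under shears.

A \emph{path} from $p$ to $q$ has one vertex, at an arbitrary position, at each integer time in $(s,t)$. Its other interior vertices are Poisson points of weight greater than $1$. Consecutive vertices form a \emph{piece}. We put
\[
L^B(p,q)=\sup_{\text{paths}}\Big\{\sum_{\text{points}}w+\sum_{\text{pieces}}(B-e)\Big\}.
\]
\end{define}

The zero background gives $L_1$.

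\begin{theorem}[Perturbation theorem]\label{thm:pert}
There are $c_0>0$, $C<\infty$ and $\mu_d>d+1$, depending only on $d$, such that the following holds for $\mu\in(d+1,\mu_d)$. If $|B|\le M$ and $M,n\ge2$, there is a constant $a$ with
\[
\E\big|L^B(p,q)-L_1(p,q)-a(t-s)\big|\le CM^Cn^{1-c_0}\qquad\text{whenever } t-s\le n .
\]
\end{theorem}

Since $\chi\to1$ as $\mu\searrow d+1$, we may and do choose $\mu_d$ so that $1-\chi<c_0/4$. The error is then much smaller than the fluctuations $n^\chi$.

\begin{remark}\label{rem:range}
Our $\mu_d$ is not explicit, because $c_0$ comes from a coupling with a small probability of success. We expect Theorems \ref{thm:limit} and \ref{thm:continuum} to hold for $d=1$ and all $\mu<7/2$, and a limit in law to exist up to $\mu=5$. We prove neither. The lattice polymer at fixed $\beta$ is also left open, since we use $\beta_N\to0$ to recover shear invariance.
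\end{remark}

Theorem \ref{thm:pert} is proved in Section \ref{sec:pert}, and Theorems \ref{thm:limit}--\ref{thm:continuum} in Section \ref{sec:fluct}. The appendix proves the estimates on paths used in both.

\section{Proof of the perturbation theorem}\label{sec:pert}

In the Lindeberg argument of \cite{KQ}, matching moments make the individual replacement errors summable. Here they add up to order $n$, and we must show that their sum is nearly deterministic. We interpolate between the backgrounds $0$ and $B$, as is common for spin glasses \cite{GT}. The derivative along the interpolation is the sum of $B$ along the optimal path, so we need a law of large numbers for the environment seen from that path. Such laws are known for generic weights by convexity \cite{Ba}, and in a solvable model \cite{MSZ}. We need a polynomial rate that does not deteriorate as $\mu\searrow d+1$.

To get it we zoom in on a random time, and regard the scale as the time parameter of a Markov chain. If two large weights pin the path on either side of the chosen time, the path between them does not depend on anything outside. This happens with positive probability at each scale where a Lyapunov function is bounded. The scheme is that of Harris' theorem \cite{MT}. The pinning is a local modification in the spirit of van den Berg and Kesten \cite{BK}, and the repeated attempts resemble the regeneration times of Sznitman and Zerner \cite{SZ}.

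\subsection{Estimates on paths}

In this subsection the weights may have any intensity $\nu$ on $(1,\infty)$ with $\nu(w,\infty)\le Cw^{-\mu}$. Constants depend on this bound, on $d$, and on $\eps$ where it appears. They are uniform in $\mu\in(d+1,\mu_d)$. We shall decrease $\mu_d$ finitely many times, in a way that depends only on $d$. Put $\kappa=d/(2d+2)<1/2$.

The field $U=L^B+e$ is invariant in law under shears. The \emph{excess} and the \emph{gain} of a path $\pi$ from $p$ to $q$ are
\[
\cE(\pi)=\sum_{\text{pieces}}e-e(p,q),\qquad G(\pi)=\sum_{\text{points}}w+\sum_{\text{pieces}}(1+|B|).
\]
The excess is the kinetic energy in the sheared frame in which $p$ and $q$ have the same position. Hence it is nonnegative, decreases when a vertex is deleted, and dominates the sum of the excesses of disjoint subpaths. Every vertex is within $\sqrt{(t-s)\cE}$ of the chord $pq$. Let $\pi_0$ be the straight path with no points, and call $\pi$ \emph{competitive} if $\cE(\pi)\le2G(\pi)+2G(\pi_0)$. Optimal paths are competitive, and $|U|\le\cE+G$ for an optimal path.

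Let $Q(r)$ be the set of pairs with $|x|\le r$ and $e(p,q)\le r$. A background is \emph{tame} if, for each small $\eps>0$ and all $r\ge r_0(\eps)$, in a given block
\[
\Prob\Big(\sup_{Q(r)}|B|>r^\eps\Big)\le r^{-1/\eps}.
\]
Put $M_\rho=M$ when $|B|\le M$, and $M_\rho=\rho^\eps$ when $B$ is tame. The environment in a time interval of length at most $r$ is \emph{$r$-regular} if for every $\rho\ge r$:
\begin{enumerate}
\item[(i)] $|B|\le2M_\rho$ on $Q(\rho)$;
\item[(ii)] for $w\ge1$, $\tau\in[1,\rho]$ and $\cE\le\rho$, every chain in $\{|x|\le\rho\}$ with weights above $w$, duration at most $\tau$ and excess at most $\cE$ has at most $C\tau(1+\cE/\tau)^\kappa/w+\log^2\rho$ points.
\end{enumerate}

\begin{lemma}\label{lem:paths}
Let $B$ be bounded or tame, and let $r$ and $h$ be large.
\begin{enumerate}
\item[(a)] The environment is $r$-regular except with probability $Cr^{1-1/\eps}$.
\item[(b)] In an $r$-regular environment, consider a path with ends in $Q(r)$, duration at most $\tau\in[1,r]$ and weights at most $\bar w$. With $\rho=C(r+\cE)$, its pieces lie in $Q(\rho)$ and
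\begin{equation}\label{gain}
G\le(\log\rho)^C\big(M_\rho\,\tau(1+\cE/\tau)^\kappa+\bar w\big).
\end{equation}
If it is competitive, then
\begin{equation}\label{comp}
\cE+G\le(\log\rho)^C\big(M_\rho^{1/(1-\kappa)}\tau+\bar w\big).
\end{equation}
In the tame case this gives $\cE+G\le(r+\bar w)^{3\eps}(\tau+\bar w)$.
\item[(c)] Fix $p,q$ with $t-s\le\tau$, $\tau\ge1$. If $h\ge(\log h)^CM_h^2\tau$, then the probability that some competitive path has $\cE+G>h$ is at most $\tau^{1+d/2}h^{d/2-\mu}(\log h)^C$.
\end{enumerate}
\end{lemma}

In particular, optimal paths exist.

Backgrounds can be coarse-grained. For an integer $n$, compute $U$ using only the weights up to $n^\chi$. Subtract $a_n(t-s)$, where $na_n$ is a median of this restricted $U((0,0),(n,0))$. Then rescale by \eqref{scaling}. The result, for pairs in a common block, is a background $B^{(n)}$. Cutting paths at the multiples of $n$ and at the points of weight above $n^\chi$ shows that the rescaled $L^B-a_n(t-s)$ is exactly $L^{B^{(n)}}$, built from the rescaled points of weight above $1$. We call this the model \emph{at scale $n$}.

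\begin{prop}\label{prop:tame}
If $|B|\le M$ and $n\ge M^{120}$ is a power of $2$, then $B^{(n)}$ is tame. The function $r_0(\eps)$ does not depend on $B$, $M$, $n$ or $\mu$.
\end{prop}

Lemma \ref{lem:paths} and Proposition \ref{prop:tame} are proved in the appendix.

\subsection{A Lyapunov function}

For the rest of this section the points are those of $\Pi$ and $|B|\le M$. Fix $\theta\in[0,1]$ and endpoints $p,q$. Let $F=L^{\theta B}(p,q)$ and let $\Gamma$ be the optimal path. Its points are almost surely unique, because the weights have a density. We break remaining ties by the lexicographic order of the positions at integer times, a rule that commutes with shears.

Let $K$ be a large power of $2$, let $n_0$ be the least power of $2$ above $M^{120}$, and let $n_k=n_0K^k$. An interval of \emph{level $k$} has integer ends and length $n_k$. For $k\ge1$ it splits into $K$ \emph{children} of level $k-1$. Let $I\subset[s,t]$ have level $k$, and let $\cF_I$ be generated by the environment outside $I$. Quantities with subscript $I$ are measured at scale $n_k$, so that $I$ becomes $[0,1]$.

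Write $U_I(x,y)$ for $U((0,x),(1,y))$ in the model at that scale, and $U_I^*$ for its value at the entrance and exit points of $\Gamma$. Let $F^I$ be the optimum, in the original units, when $U_I$ is replaced by zero. It is $\cF_I$-measurable, and
\[
X_I:=\frac{F-F^I}{n_k^\chi}=\max_{x,y}\big(U_I(x,y)-D_I(x,y)\big).
\]
Here the \emph{deficit} $D_I$ is $\cF_I$-measurable, takes values in $[0,\infty]$, and has infimum zero. Clearly $X_I\le U_I^*$. Testing an $\cF_I$-measurable pair with $D_I\le1$ and using Proposition \ref{prop:tame} gives
\begin{equation}\label{Xminus}
\E[(X_I)_-\mid\cF_I]\le C .
\end{equation}
Let $w_I$ be the largest weight on $\Gamma$ in $I$, or zero if there is none. Define
\[
Y_I=1+w_I+(|X_I|+|U_I^*|)^{1/2},\qquad V_I=\E\big[\sqrt{Y_I}\mid\cF_I\big].
\]

\begin{lemma}\label{lem:lyap}
If $K=K(d)$ is large enough, then $\frac1K\sum_J\E[V_J\mid\cF_I]\le\frac12V_I+C$, where $J$ runs over the children of $I$.
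\end{lemma}

\begin{proof}
We condition on $\cF_I$. Let $m$ be a median of $Y_I$, so that $\sqrt m\le2V_I$. In this proof only the constants written $C_K$ depend on $K$. Identify a pair $(x,y)$ with the line from $(0,x)$ to $(1,y)$. For $h\ge1$, form a set $\cD(h)$ by choosing one pair with $D_I\le h$ from each unit cube of $\R^{2d}$ that contains such a pair. We claim that
\begin{equation}\label{count}
|\cD(h)|\le C(h+m^2)^{2\mu}.
\end{equation}

Take $l$ lines from $\cD(h)$. For $t\in[1/4,1/3]$, the unit cubes that a line visits at times $t$ and $t+1/3$ determine it up to $C$ choices. So the lines visit at least $c\sqrt l$ cubes at one of these two times. The union of the unit tubes around them, over times in $[1/4,2/3]$, therefore has volume at least $c\sqrt l$. If $l\ge C$, then with probability at least $0.9$ this union contains a point of weight at least $cl^{1/(2\mu)}$. The background at this scale is tame and independent of that point. So with conditional probability at least $0.9$ it is bounded by $C$ on the two pieces that join the point to the ends of its line. In that case $X_I\ge cl^{1/(2\mu)}-h-C$. Since $X_I\le m^2$ with probability at least $1/2$, \eqref{count} follows.

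Let $y_0=\max(\sqrt m,C_K)$, and let $y\ge y_0$ be a power of $2$. Then $|\cD(y^2)|\le y^C$. Call $y$ \emph{good} if both of the following hold for every line in $\cD(y^2)$:
\begin{enumerate}
\item in the frame of the line, the environment in $I$ is $y^2$-regular at scale $n_{k-1}$;
\item at most $m_0$ points of weight above $y^{3/4}$ lie within distance $y^{2/3}$ of the line.
\end{enumerate}
The expected number of points in the second condition is $Cy^{2d/3-3\mu/4}\le Cy^{-3/4}$. Choosing $m_0$ large and $\eps$ small, in terms of $d$ only, we get $\Prob(y\text{ is not good})\le1/y$. Hence the least good $y^*\ge\max(y_0,Y_I)$ satisfies
\begin{equation}\label{ystar}
\E\sqrt{y^*}\le2V_I+2\sqrt{y_0}+C\le CV_I+C_K .
\end{equation}

Now let $y=y^*$. The deficit of $\Gamma$ is $U_I^*-X_I\le y^2$, so its entrance and exit points are within distance $C$ of a line in $\cD(y^2)$. At scale $n_{k-1}$ its weights are at most $Ky$. By Lemma \ref{lem:paths}(b) its excess in $I$ is at most $y^{1.1}$, so it stays within $y^{2/3}$ of that line. Therefore $w_J\le Ky^{3/4}$ for all but $m_0$ children, and $w_J\le Ky$ for all of them. Applying Lemma \ref{lem:paths}(b) in each child gives $|U_J^*|\le y^{7\eps}(1+w_J)$. Thus $Y_J\le C(w_J+y^{3/4})+(X_J)_-^{1/2}$, and by \eqref{Xminus}
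\[
\frac1K\sum_J\E\sqrt{Y_J}\le\frac{Cm_0}{\sqrt K}\,\E\sqrt{y^*}+C_K\big(\E\sqrt{y^*}\big)^{3/4}.
\]
Insert \eqref{ystar} and take $K$ large.
\end{proof}

\subsection{Coupling across scales}

Let $S_j$ be the sum of $B$ over the pieces of $\Gamma$ in block $j$, and let $[S_j]_R$ be its truncation to $[-R,R]$. For an interval $I$ of level $k$, let $f_I$ be the average of $[S_j]_R$ over its blocks. Let $\bar f_\theta$ be the expectation of $f_{[0,n_k]}$ for the problem from $(0,0)$ to $(n_k,0)$.

\begin{lemma}\label{lem:mix}
$\big|\E[f_I\mid\cF_I]-\bar f_\theta\big|\le CRe^{-ck}V_I$, where $c,C$ depend only on $d$.
\end{lemma}

\begin{proof}
We couple the given problem, conditioned on $\cF_I$, with the one that defines $\bar f_\theta$. For the latter $V\le C$, by Lemma \ref{lem:paths}(c). Choose $I=I_k\supset I_{k-1}\supset\dots\supset I_0$ by passing each time to a uniformly random child, with the same choices in both copies. At each step reveal the environment in $I_i\setminus I_{i-1}$. The mean of $f_{I_0}$ over these choices is $f_I$. So it suffices to make $f_{I_0}$ agree in the two copies except with probability $Ce^{-ck}V_I$.

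In each copy, the environment inside the current interval will always be a fresh sample given the joint past. Hence the sum $\mathsf V_i$ of the two values of $V_{I_i}$ satisfies
\begin{equation}\label{drift}
\E[\mathsf V_{i-1}\mid\text{past}]\le\tfrac12\mathsf V_i+C .
\end{equation}
For a suitable $V_0$, the probability that $\mathsf V$ stays above $V_0$ for $j$ steps from level $i$ is therefore at most $(3/4)^j\mathsf V_i$. While $\mathsf V>V_0$ we let the copies evolve independently. When $\mathsf V_i\le V_0$ we begin an \emph{attempt}, which we describe at scale $n_i$.

\emph{The attempt.} In each copy, apply a shear determined by the past so that the pair $(0,0)$ has deficit at most $1$. In these frames give both copies the same environment $\omega$ in $I_i$, until failure is declared. For a large constant $H$, consider the two sets of points with $|x|\le1$, weight in $(4H,5H]$, and time in $[\frac1{2K},\frac1K]$ or $[1-\frac1K,1-\frac1{2K}]$ respectively. Let $\omega^-$ be $\omega$ with all points in these sets removed. Its law has density at most $2$ with respect to that of $\omega$. Let $A$ be the event that each set contains exactly one point and that $I_{i-1}$ is neither the first nor the last child. Then $A$ is independent of $\omega^-$ and has probability at least $c(H)>0$. Let $\Delta$ be the minimum over the two copies of $X_{I_i}(\omega)-X_{I_i}(\omega^-)$.

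Suppose that $A$ occurs and $\Delta>6H$. Deleting one of the two points from a path costs at most $5H+3M/n_i^\chi\le5H+3$. So both optimal paths must use both points. They then coincide between these points, and $f_{I_0}$ agrees in the two copies.

Since $\mathsf V_i\le V_0$, we have $\Prob(X_{I_i}(\omega^-)>H/10)\le CH^{-1/4}$ in each copy. On $A$, the path from $(0,0)$ to $(1,0)$ through the two points shows that $X_{I_i}(\omega)\ge8H-C$ plus three values of a tame background. We can therefore fix $H$ so that
\begin{equation}\label{succ}
\Prob(A,\ \Delta\ge7H)\ge c(H)/2 .
\end{equation}

\emph{Detecting failure.} Define $\Delta_j$ like $\Delta$, with $F^{I_{i-j}}$ in place of $F$. It is known after $j$ steps. By \eqref{drift}, $\E|X_{I_{i-j}}|^{1/4}\le C$ in each copy, both for $\omega$ and for $\omega^-$. For $K$ large this gives
\begin{equation}\label{approx}
\Prob\big(|\Delta-\Delta_j|>2^{-j-1}\big)\le C(2^jK^{-\chi j})^{1/4}\le C2^{-j}.
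\end{equation}
Declare failure at the first $j\ge j_0$ at which $A$ does not hold or $\Delta_j<6H+1+2^{-j}$. This is a stopping time, so the environment inside $I_{i-j}$ is still fresh when it occurs. By \eqref{succ} and \eqref{approx} we can fix $j_0$ so that, with probability at least $c$, failure is never declared. Failure at step $j>j_0$ requires $|\Delta_j-\Delta_{j-1}|\ge2^{-j}$, which has probability at most $C2^{-j}$. If level $0$ is reached without failure, then $\Delta>6H$ except with probability $C2^{-i}$.

\emph{Conclusion.} After a failure we wait until $\mathsf V\le V_0$ and try again. A failed attempt and the subsequent wait last more than $2j$ steps only if failure occurs after step $j$, or $\mathsf V>V_0$ from step $j$ to step $2j$. Both events have probability at most $Ce^{-cj}$. So the lengths of these cycles have uniform exponential tails, and each attempt is the last one with conditional probability at least $c$. Consequently, except with probability $Ce^{-ck}V_I$, an attempt that never fails begins at a level above $k/2$.
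\end{proof}

\subsection{Interpolation}

\begin{proof}[Proof of Theorem \ref{thm:pert}]
Work in the frame of the chord $pq$. By Lemma \ref{lem:paths}(c), the optimal path has $\E[\cE+G]\le M^{2+o(1)}n^{1+o(1)}$. Since $|L^B-L_1|$ is at most $M$ times the number of pieces of one of the two optimal paths, we may assume $n\ge M^{1000}$ and $n$ large. Let $k$ be the largest level with $n_k\le n^{1/4}$. Then $e^{-ck}\le Cn^{-c_1}$ for some $c_1=c_1(d)\in(0,1/16)$. Put $R=n^{c_1/3}$, and decrease $\mu_d$ so that $1-\chi\le c_1/3$. Fill $[s,t]$ with disjoint intervals $I$ of level $k$, leaving out at most $Cn_k$ blocks.

Let $r^*$ be the least power of $2$ above $C(n+\cE+G)$ for which the environment is $r^*$-regular, both at the original scale and at scale $n_k$. Then $\E r^*\le n^C$. By (ii), the number of pieces of $\Gamma$ in block $j$ is at most $C(1+\cE_j)^{1/2}+C\log^2r^*$, where $\cE_j$ is its excess in that block. Hence $\E\sum_jS_j^2\le M^4n^{1+o(1)}$, and
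\begin{equation}\label{rem}
\E\Big|\sum_jS_j-(t-s)\bar f_\theta-\sum_In_k(f_I-\bar f_\theta)\Big|\le M^4n^{1+o(1)}\big(R^{-1}+n^{-1/4}\big).
\end{equation}
Lemma \ref{lem:paths}(b) at scale $n_k$ gives $Y_I\le C(1+w_I+(r^*)^{3\eps})+(X_I)_-^{1/2}$. Also $\sum_Iw_I\le G/n_k^\chi$. Since $\eps$ is arbitrary here,
\begin{equation}\label{Vsum}
\sum_In_k\,\E V_I\le M^2n^{2-\chi+o(1)} .
\end{equation}

We now let $\theta$ vary. The function $F_\theta=L^{\theta B}(p,q)$ is convex, with derivative $\sum_jS_j$ for almost every $\theta$. Put
\[
D_\theta=F_\theta-F_0-(t-s)\int_0^\theta\bar f_u\,du,\qquad \phi(z)=\sqrt{z^2+n}.
\]
Then $\frac{d}{d\theta}\E\phi(D_\theta)=\E\big[\phi'(D_\theta)\big(\sum_jS_j-(t-s)\bar f_\theta\big)\big]$, with $|\phi'|\le1$ and $|\phi''|\le n^{-1/2}$. Define the $\cF_I$-measurable variable $D^I_\theta$ by replacing $F_\theta,F_0$ with $F^I_\theta,F^I_0$. Marking the value of the parameter by a superscript, we have
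\[
|\phi'(D_\theta)-\phi'(D_\theta^I)|\le\min\big(2,\ n^{-1/4}(|X_I^\theta|+|X_I^0|)\big)\le Cn^{-1/16}\Big(\sqrt{Y_I^\theta}+\sqrt{Y_I^0}\Big).
\]
Together with Lemma \ref{lem:mix}, this gives
\[
\big|\E[\phi'(D_\theta)(f_I-\bar f_\theta)]\big|\le CRn^{-c_1}\,\E[V_I^\theta+V_I^0].
\]
Sum over $I$, use \eqref{rem} and \eqref{Vsum}, and integrate over $\theta$. We obtain
\[
\E|D_1|\le\sqrt n+M^4n^{1-c_1/3+o(1)} .
\]
This is the theorem, with $c_0=c_1/4$ and $a=\int_0^1\bar f_u\,du$.
\end{proof}

\section{Fluctuations of heavy-tailed polymers}\label{sec:fluct}

\subsection{Construction of the limit}

\begin{cor}\label{cor:tame}
If $B$ is tame, then for each $n\ge2$ there is $a$ such that, whenever $t-s\le n$,
\[
\Prob\big(|L^B(p,q)-L_1(p,q)-a(t-s)|>n^{1-c_0/2}\big)\le Cn^{-c_0/4}.
\]
The constant $C$ depends on $B$ only through $r_0(\cdot)$.
\end{cor}

\begin{proof}
Truncate $B$ at $\pm n^{3\eps}$, and work in the frame of the chord. By Lemma \ref{lem:paths}(c) with $h=n^2$, except with probability $C/n$ the optimal paths for both backgrounds have their pieces in $Q(n^3)$, and the backgrounds agree there. Apply Theorem \ref{thm:pert} with $\eps$ small.
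\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
Let $\delta'\in[\delta/2,\delta]$, and change units by \eqref{scaling} so that $\delta$ becomes $1$. Unit time becomes $n=\delta^{-1/\chi}$. Then $L_{\delta'}$ becomes $L^B$, where $B$ is the function $U$ computed from the weights in $(\delta'/\delta,1]$. This background is tame, uniformly in $\delta'/\delta$, by Lemma \ref{lem:paths}(a,b) with those weights rounded up to $2$. Apply Corollary \ref{cor:tame} with horizon $n\log n$, and recall that $1-c_0/2<\chi$. We get a constant $a(\delta,\delta')$ such that, for fixed $p,q$ and small $\delta$,
\[
\Prob\big(|L_{\delta'}(p,q)-L_\delta(p,q)-a(\delta,\delta')(t-s)|>\delta^c\big)\le C\delta^c .
\]
This is summable over dyadic $\delta$. So there is a function $a(\delta)$ such that $L_\delta(p,q)-a(\delta)(t-s)$ converges in probability for all $p,q$.

To identify $a(\delta)$, put $\psi(n)=n^{\chi-1}a(n^{-\chi})$ and $\ell(n)=L_1((0,0),(n,0))$. By scaling, $n^{-\chi}(\ell(bn)-bn\psi(n))$ converges in law for each $b>0$. Comparing $b=2$ at $n$ with $b=1$ at $2n$ shows that $n^{1-\chi}(\psi(2n)-\psi(n))$ converges. By the superadditive ergodic theorem, $\ell(n)/n$, and hence $\psi(n)$, tends to some $c_\mu\in(0,\infty]$. Summing the differences shows that $c_\mu<\infty$ and that $n^{1-\chi}(c_\mu-\psi(n))$ converges. In other words, $a(\delta)-c_\mu\delta^{1-1/\chi}$ converges. This proves that $\cL_\mu$ exists.

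For \eqref{tail}, take $\delta=n^{-\chi}$ with $n$ a power of $2$. By Proposition \ref{prop:tame}, the centered $L_\delta((0,0),(1,0))$ differs by a bounded constant from $L^B((0,0),(1,0))$, with $B$ uniformly tame. Fix $\eta\in(0,1/(4d))$. Outside an event of probability $o(y^{d/2-\mu})$, the following hold:
\begin{enumerate}
\item the environment is $y^2$-regular;
\item all competitive paths have $\cE\le y^{1+\eta}$, by Lemma \ref{lem:paths}(c);
\item at most one point of weight above $y^{3/4}$ lies within $y^{(1+\eta)/2}$ of the axis.
\end{enumerate}
By \eqref{gain}, the lighter points and the background then contribute $o(y)$. So, up to an error $o(y)$, $L^B$ is the positive part of the maximum of $w-|x|^2/(2t(1-t))$ over the points. Hence, uniformly in $n$, its tail is asymptotic to
\[
\int_0^1\!\!\int_{\R^d}\Big(y+\frac{|x|^2}{2t(1-t)}\Big)^{-\mu}dx\,dt,
\]
which equals the right side of \eqref{tail}.
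\end{proof}

Write $p_n=(ns,n^\zeta x)$ and $q_n=(nt,n^\zeta y)$. We say that a sequence of fields $\Phi_n$ is \emph{attracted to $\cL_\mu$} if $n^{-\chi}(\Phi_n(p_n,q_n)-b_n(t-s))$ converges to $\cL_\mu$ in finite-dimensional distributions, for some constants $b_n$.

\begin{prop}\label{prop:zero}
Suppose that $|B_n|\le M_n\le n^{1/200}$, and that the weight intensities satisfy $\sup_{w\ge1}|w^\mu\nu_n(w,\infty)-1|\to0$. Then $L^{B_n}$ is attracted to $\cL_\mu$.
\end{prop}

\begin{proof}
Fix a large $m$, and pass to a scale $n'$ that is a power of $2$ with $m'=n/n'\in[m,2m)$. For large $n$ the new background is tame, by Proposition \ref{prop:tame}. By Lemma \ref{lem:paths}(c), the optimal paths lie with high probability in a region that does not depend on $n$. In that region the points can be coupled with those of $\Pi$ so that, with probability tending to one, the locations agree and the weights differ by $o(1)$. By Corollary \ref{cor:tame} the field then equals $L_1$, up to a multiple of the time and an error $O(m^{1-c_0/2})=o(m^\chi)$, with probability tending to one as $n\to\infty$ and then $m\to\infty$. Since $L_1$ is attracted to $\cL_\mu$ by Theorem \ref{thm:limit}, a diagonal argument completes the proof.
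\end{proof}

\subsection{Positive temperature}

\begin{prop}\label{prop:pos}
Let $Z_n$ be the sum \eqref{Z} over a Poisson process of intensity $dt\,dx\,\nu_n(dw)$, with factors $\lambda_n(w)\ge0$. Suppose that:
\begin{enumerate}
\item the measures $\nu_n$ have bounded mass, and $w^\mu\nu_n(w,\infty)\to1$ as $w\to\infty$, uniformly in $n$;
\item $\lambda_n(w)\le n^Ce^w$ for all $w$, and $\lambda_n(w)\ge n^{-C}e^w$ for $w\ge2$.
\end{enumerate}
Then $\log Z_n$ is attracted to $\cL_\mu$.
\end{prop}

\begin{proof}
Fix finitely many pairs of endpoints. Put $T=\sqrt n$ and $W=T^\chi$. Take a grid of times of spacing $T$ whose distance from the end times is at least $1$; the position of the blocks plays no role in Proposition \ref{prop:zero}. With probability tending to one, for all $\rho\ge n$ the region $|x|\le\rho$ contains at most $\rho^C$ points in the relevant time interval, and their times are at least $\rho^{-C}$ from one another, from the grid and from the end times. In this region, the prefactor of a heat kernel and the sum or integral over one vertex each cost a factor of at most $\rho^C$. We may thus bound sums over chains by Lemma \ref{lem:paths}, applied to all the points, with weights rounded up to at least $2$ and with $M_\rho=C\log\rho$. In particular, paths of excess above $n^2$ make up a negligible fraction of $Z_n$.

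Call a point light if its weight is at most $W$. For $p,q$ in one interval of the grid, let $Z^-(p,q)$ be the sum \eqref{Z} over the chains of light points with excess at most $n^2$. In the units \eqref{scaling} with $T$ in place of $n$, the function $B=W^{-1}\log(Z^-/g)$ is a background. Insert vertices at the grid times, using the semigroup property of $g$. Up to a factor $1+o(1)$, $Z_n$ is then the sum and integral over paths of $\prod\lambda_n\prod_{\text{pieces}}Z^-$, where the first product is over the heavy points of the path.

Consider any piece of a path of excess at most $n^3$. By \eqref{comp},
\[
0\le\log(Z^-/g)\le T(\log n)^C .
\]
Moreover, $\log Z^-$ changes by at most $1$ when the ends move by $n^{-C}$, because the time gaps are polynomial and chains near the cutoff are negligible. Truncate $B$ at $M=T^{1-\chi}(\log n)^C$. Comparing the sum and integral with their largest term gives, with probability tending to one,
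\[
L^{B-b}\le W^{-1}\log Z_n\le L^{B+b},\qquad b=CW^{-1}\log n .
\]
Here we used Lemma \ref{lem:paths}(c) to see that the optimal paths have excess at most $n^2$.

The problem has $n/T=\sqrt n$ blocks per macroscopic unit of time. For $\mu_d$ close enough to $d+1$, Proposition \ref{prop:zero} applies to $B-b$. The two bounds differ by at most $2b$ times the number of pieces of an optimal path. By Lemma \ref{lem:paths}(c), this is at most $M^2n^{1/2+o(1)}/W=o((n/T)^\chi)$ with probability tending to one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:continuum}]
Put $w=\beta\xi$ and $\ell=\beta^{-2\mu/(d+2)}$. Divide time by $\ell$ and space by $\sqrt\ell$. The intensity of the weights above $w$ becomes asymptotic to $w^{-\mu}$, and $\lambda$ and $Z$ are multiplied by constants. Proposition \ref{prop:pos} applies with $n=N/\ell$, and $n^\chi=H_N$.
\end{proof}

\subsection{The lattice polymer}

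We now prove Theorem \ref{thm:lattice}. Write $\beta=\beta_N$ and put
\[
\ell=(4\beta^\mu)^{-2/3},\qquad n=\frac N{2\ell},\qquad\text{so that}\qquad n^\chi=(2\beta^{2\mu}N^3)^{1/(2\mu-1)} .
\]
Both $\ell$ and $n$ are positive powers of $N$, and $1-\chi\le\mu-2<\alpha/C_*$. Place the site $(i,j)$ at $(t,x)=\big(\frac{i+j}{4\ell},\frac{i-j}{2\sqrt\ell}\big)$. Each site then has a cell of area $\beta^\mu$, and the polymer runs from $(0,0)$ to $(n,0)$. We ignore the weights of the two end sites, which contribute $o(1)$. Below, $\Lambda$ is a power of $\log N$ that may change from line to line, and all statements hold with probability tending to one.

\medskip\noindent Step 1. \textbf{Averaging the small weights.}
Call a site large if $w=\beta\xi>1$, and let $m=\E[e^{\beta\xi}\mid\beta\xi\le1]=1+O(\beta)$. Let $\bar Z$ be the conditional mean of $e^F$ given the large sites and their weights. The ratio $e^F/\bar Z$ has mean one. It is also an average over paths of $\prod(e^{\beta\xi}/m)$, the product being over the small sites of the path. Since $\xi$ has finite variance, Jensen's inequality gives $\E[F-\log\bar Z]\ge-C\beta^2N$. Hence $\E|F-\log\bar Z|\le2+C\beta^2N$. For $C_*$ large this is $o(n^\chi)$, because $\beta^2N\le CnN^{-\alpha/2}$.

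Up to a deterministic factor, $\bar Z$ equals
\[
S=\sum_{\text{chains of large sites}}\ \prod(e^{w_i}/m-1)\prod P(p_i,p_{i+1}),
\]
where $P$ is the transition probability of the random walk. Realize the large weights as the maxima over cells of a Poisson process with
\[
\nu_n(w,\infty)=-\beta^{-\mu}\log\Prob(\beta\xi\le w),\qquad w\ge1 .
\]
Let $Z_n$ be the sum \eqref{Z} over this process, with $\lambda_n=\ell^{-1/2}(e^w/m-1)$. Proposition \ref{prop:pos} applies to $Z_n$. It remains to show that $\log S-\log Z_n=o(n^\chi)$.

Put $A=\ell^{1/20}$. Call a chain \emph{mild} if each of its segments has duration at least $1/A$ and slope at most $A$. For a segment of duration $\tau$ that satisfies these bounds up to a factor $2$, Stirling's formula gives
\begin{equation}\label{llt}
|\log(\ell^{1/2}P/g)|\le\ell^{-1/4}(1+\tau),
\end{equation}
even if the ends are moved within their cells. For every segment, $P\le e^{-e(p,q)}$ by Hoeffding's inequality.

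\medskip\noindent Step 2. \textbf{Counting close pairs.}
The counting bound (ii) is a first moment estimate. For chains from the origin, with energy bounded by a number at least $n\Lambda$, it holds for the large sites as well. Indeed, the Gaussian integrals in its proof are replaced by Gaussian sums whose variance is at least of the order of the squared lattice spacing. So in both $S$ and $Z_n$ we may restrict to chains of energy at most $n\Lambda$. These have at most $n\Lambda$ points.

For dyadic $w\ge1$, call two points of weight above $w$ \emph{close} if their times differ by at most $w/A$ and their positions by at most $w$. Close pairs have density at most $Cw^{-2}/A$, and no point has more than $\Lambda$ close partners. Hence, from the points of a chain that have a close partner, we can extract a fraction $1/\Lambda$ whose pairs are disjoint. The first moment estimate applies to chains of such pairs, with density $Cw^{-2}/A$. It follows that on every chain under consideration
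\begin{equation}\label{close}
\#\{\text{points of weight above $w$ with a close partner}\}\le\Lambda\Big(\frac n{w\sqrt A}+1\Big).
\end{equation}

\medskip\noindent Step 3. \textbf{Pruning.}
Order the points of a chain by weight, with the endpoints counted as the heaviest. Remove every point that is within time $1/A$ of a heavier one, or is joined to a heavier one by a line of slope above $A$. What remains is mild. On the time interval between two points joined by such a steep line, the energy is at least $A^2/2$ times the length. So the union of these intervals has measure at most $n\Lambda/A^2$.

Suppose that a point of weight in $(w,2w]$ is removed. In the subchain of weights above $w$, look at the adjacent segment in the direction of the heavier point. One of three things happens:
\begin{enumerate}
\item it lasts longer than $w/A$ and lies in the union above;
\item it lasts at most $w/A$ and has energy at least $wA/2$;
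\item it joins a close pair, or is the first or last segment.
\end{enumerate}
There are at most $n\Lambda/(wA)$ segments of the first two kinds. So the number of removed points of this weight also satisfies \eqref{close}.

No point heavier than $w_1=\max(1,nA^{-1/10})$ is removed. Indeed, there are at most $\Lambda A^{1/5}$ such points in $|x|\le n\Lambda$. Their times and the end times are at least $nA^{-1/2}$ apart, so the slopes between them are at most $\Lambda A^{1/2}$. Summing over dyadic $w$, we get
\[
\sum_{\text{removed}}(w+\log N)\le\Lambda nA^{-1/10}.
\]
Removing points decreases the energy. Each removed point accounts for a factor of at most $N^Ce^w$, which includes the number of ways to put it back. Hence, using \eqref{llt}, restricting either sum to mild chains changes its logarithm by at most $\Lambda(1+nA^{-1/10})$.

Finally, map a mild chain of sites to the heaviest Poisson points of its cells, and a mild chain of Poisson points to its sites. The first map is injective. The second does not decrease the weights, and its multiplicity is at most $\exp(\Lambda(1+n/\sqrt A))$ by \eqref{close} with $w=1$. By \eqref{llt},
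\[
|\log S-\log Z_n|\le\Lambda\big(1+n\ell^{-1/200}\big).
\]
Since $\ell\ge cN^\alpha$ and $n^{1-\chi}\le N^{\alpha/C_*}$, this is $o(n^\chi)$ for $C_*$ large. This proves Theorem \ref{thm:lattice}.\qed

\appendix
\section{Estimates on optimal paths}

\subsection{Proof of Lemma \ref{lem:paths}}

The first moment bound below is of the kind used for entropy-controlled last-passage percolation by Berger and Torri \cite{BT2}.

\begin{proof}
(a) Condition (i) follows from a union bound over the blocks and over dyadic $\rho$. For (ii), we count chains of $k+2$ points with weights above $w$, duration at most $\tau$ and excess at most $\cE\ge1$. Fix the two extreme points and the time gaps $s_0,\dots,s_k$. Bound the indicator of the constraint by $e^{k-k\cE(\pi)/\cE}$. The Gaussian integral over the inner positions is then
\[
e^k(2\pi\cE/k)^{dk/2}\Big(\prod s_i\Big/\sum s_i\Big)^{d/2}\le\big(C\cE\tau/k^2\big)^{dk/2}.
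\]
The inner times contribute $\tau^k/k!$. So the expected number of chains is at most
\[
\rho^C\big(Cw^{-\mu}\tau^{1+d/2}\cE^{d/2}k^{-d-1}\big)^k .
\]
As $\mu\ge d+1$, this is at most $\rho^Ce^{-k}$ once $k\ge C\tau(\cE/\tau)^\kappa/w$. Take $k\ge\frac12\log^2\rho$ as well, and sum over dyadic $\rho,\tau,\cE$ and $w\le C\rho$. The bound for $w=C\rho$ covers the larger values of $w$.

(b) The total kinetic energy is at most $r+\cE$, so the pieces lie in $Q(\rho)$. By (ii) with $w=1$, there are at most $C\tau(1+\cE/\tau)^\kappa+\log^2\rho$ pieces. Summing (ii) over dyadic $w\le\bar w$ bounds the total weight, and \eqref{gain} follows. For a competitive path, $\cE$ is at most four times the right side of \eqref{gain}. Solving this inequality gives \eqref{comp}. The last assertion follows because $1/(1-\kappa)<2$.

(c) Work in the frame of the chord, and let $h'=2^jh$, $j\ge0$. Suppose that the environment is $h'$-regular and that a competitive path has $\cE+G\in(h',2h']$. By \eqref{comp}, it contains a point of weight at least $h'/(\log h')^C$. This point is within $\sqrt{2\tau h'}$ of the chord. The expected number of such points is at most $\tau^{1+d/2}(h')^{d/2-\mu}(\log h')^C$. Sum over $j$ and use (a).
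\end{proof}

\subsection{Proof of Proposition \ref{prop:tame}}

We use Talagrand's convex distance inequality \cite{Ta} in the following form. Let $\Phi$ be a function of independent variables $\omega_1,\dots,\omega_n$. Suppose that for each $\omega$ in an event of probability at least $3/4$ there are $c_j\ge0$ with $\sum c_j^2\le\sigma^2$ and
\[
\Phi(\omega')\ge\Phi(\omega)-\sum_{j:\,\omega_j'\ne\omega_j}c_j\qquad\text{for all }\omega' .
\]
Then the probability that this event occurs and $\Phi$ is more than $u\sigma$ from its median is at most $Ce^{-u^2/4}$.

\begin{lemma}\label{lem:step}
Let $|B|\le M$, let $n$ be an integer, and use only the weights up to $n^\chi$. Let $r\ge nM$ be large. There is a constant $a$ such that, except with a probability smaller than any power of $1/r$,
\[
|U(p,q)-a(t-s)|\le\sigma:=(\log r)^C\big(M^{d/(2d+4)}n+M^2n^{3/4}\big)
\]
for all $(p,q)\in Q(r)$ with times in $[0,n]$.
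\end{lemma}

\begin{proof}
We write $\Lambda$ for powers of $\log r$, and allow the power in $\sigma$ to increase from line to line. Assume that the environment is $r^3$-regular. By \eqref{comp}, optimal paths with ends in $Q(r^3)$ have excess at most $nh$, where $h=\Lambda M^{1/(1-\kappa)}$. For durations at most $1$, \eqref{comp} gives $|U|\le\Lambda(M^2+n)\le\sigma$.

Let $s,t$ be integers. If some blocks are resampled, we can replace the optimal path by a single piece in each of them. In block $j$ this loses at most $c_j=2M+\sum(w+M)$, where the sum is over the points of the path in that block. By (ii), the path has at most $\Lambda nh^\kappa/w$ points of weight in $(w,2w]$, and at most $\Lambda(1+\sqrt{nh}/w)$ of them in any one block. Summing over dyadic $w\le n$,
\begin{align*}
\Big(\sum_jc_j^2\Big)^{1/2}&\le2M\sqrt n+\Lambda\sum_w(w+M)\Big(\frac{nh^\kappa}w\Big)^{1/2}\Big(1+\frac{\sqrt{nh}}w\Big)^{1/2}\\
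&\le\Lambda\big(nh^{\kappa/2}+Mn^{3/4}h^{1/2}\big)\le\sigma .
\end{align*}
Let $m(j)$ be a median of $U((0,0),(j,0))$. By Talagrand's inequality and shear invariance, $|U(p,q)-m(t-s)|\le\sigma$ simultaneously for all pairs in $Q(r^3)$ with integer times and positions on a grid of mesh $r^{-20}$. This extends to all positions, since we can straighten the first and last blocks, at cost at most $2\sigma$, and then move the ends.

Cutting an optimal path at an integer time bounds $U$ from above by a sum of two values of $U$. Cutting the chord bounds it from below in the same way. Hence $|m(i+j)-m(i)-m(j)|\le\sigma$ for $i+j\le n$. Let $a=m(n)/n$, and let $j$ maximize $|m(j)-aj|$ over $1\le j\le n$. Doubling $j$ or $n-j$, whichever is at most $n/2$, shows that this maximum is at most $3\sigma$. Finally, cutting off the two partial blocks in the same way handles noninteger times, since $|a|\le\Lambda M^2\le\sigma$.
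\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tame}]
Assume that $\chi\ge0.99$ and $20(1-\chi)<1/(d+2)$. Fix a small $\eps$ and write $u=r^\eps$. We prove the following by induction over the powers $n$ of $2$, with a constant $r_0(\eps)$: if $r\ge r_0$ and $nu^{20}\ge M^{120}$, then
\begin{equation}\label{ind}
\Prob\Big(\sup_{Q(r)}|B^{(n)}|>u\Big)\le r^{-1/\eps}.
\end{equation}
This implies the proposition. Whenever a bound as in Lemma \ref{lem:step} holds with some constant $a$, it also holds, up to a factor $2$, with the constant given by the median.

Suppose first that $n\le u^{20}$. Then $M\le u^{1/3}$. Lemma \ref{lem:step} with radius $r^2$ gives \eqref{ind}, since
\[
\sigma/n^\chi\le(\log r)^C\big(u^{1/6+1/(d+2)}+u^{2/3}\big)=o(u).
\]

Now let $n>u^{20}$, and let $K$ be the power of $2$ in $(u^{20}/2,u^{20}]$. The induction hypothesis applies to $B^{(n/K)}$ at every radius $\rho\ge r^2$, because $(n/K)\rho^{20\eps}\ge nu^{20}$. So the environment at scale $n/K$ is $r^2$-regular on $K$ blocks, except with probability $CKr^{-2/\eps}$. At that scale the pairs in \eqref{ind} lie in $Q(rK)$ and the weights are at most $K$. By Lemma \ref{lem:paths}(b), the optimal paths have their pieces in $Q(r^2)$. The same is true when the background is truncated at $\pm2u^2$, so this truncation does not change their values. Apply Lemma \ref{lem:step} to the truncated background, with $K$ blocks and radius $r^2$. It gives
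\[
\sigma/K^\chi\le(\log r)^C\big(u^{d/(d+2)+20(1-\chi)}+u^{4-20(\chi-3/4)}\big)=o(u).
\]
The total exceptional probability is below $r^{-1/\eps}$ when $r_0$ is large, which proves \eqref{ind}.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AL} A. Auffinger and O. Louidor. Directed polymers in a random environment with heavy tails. \emph{Comm. Pure Appl. Math.} 64, 2011.
\bibitem{BCK} Y. Bakhtin, E. Cator and K. Khanin. Space-time stationary solutions for the Burgers equation. \emph{J. Amer. Math. Soc.} 27, 2014.
\bibitem{BSV} J. Baslingker, D. Spivak and B. Vir\'ag. The shape function of last passage percolation up to constants. arXiv:2611.24319.
\bibitem{Ba} E. Bates. Empirical measures, geodesic lengths, and a variational formula in first-passage percolation. \emph{Mem. Amer. Math. Soc.} 293, 2024.
\bibitem{BK} J. van den Berg and H. Kesten. Inequalities for the time constant in first-passage percolation. \emph{Ann. Appl. Probab.} 3, 1993.
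\bibitem{BL} Q. Berger and H. Lacoin. The continuum directed polymer in L\'evy noise. arXiv:2007.06484.
\bibitem{BT} Q. Berger and N. Torri. Directed polymers in heavy-tail random environment. \emph{Ann. Probab.} 47, 2019.
\bibitem{BT2} Q. Berger and N. Torri. Entropy-controlled last-passage percolation. \emph{Ann. Appl. Probab.} 29, 2019.
\bibitem{BBP} G. Biroli, J.-P. Bouchaud and M. Potters. Extreme value problems in random matrix theory and other disordered systems. \emph{J. Stat. Mech.}, 2007.
\bibitem{DOV} D. Dauvergne, J. Ortmann and B. Vir\'ag. The directed landscape. \emph{Acta Math.} 229, 2022.
\bibitem{DZ} P. S. Dey and N. Zygouras. High temperature limits for $(1+1)$-dimensional directed polymer with heavy-tailed disorder. \emph{Ann. Probab.} 44, 2016.
\bibitem{GGN} S. Ganguly, V. Ginsburg and K. Nam. Last passage percolation in hierarchical environments. Preprint, 2024.
\bibitem{GLBR} T. Gueudr\'e, P. Le Doussal, J.-P. Bouchaud and A. Rosso. Ground-state statistics of directed polymers with heavy-tailed disorder. \emph{Phys. Rev. E} 91, 2015.
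\bibitem{GT} F. Guerra and F. L. Toninelli. The thermodynamic limit in mean field spin glass models. \emph{Comm. Math. Phys.} 230, 2002.
\bibitem{HM} B. Hambly and J. B. Martin. Heavy tails in last-passage percolation. \emph{Probab. Theory Related Fields} 137, 2007.
\bibitem{KSZ} B. Ko{\l}odziejek, E. Sorensen and X. Zeng. KPZ and Edwards-Wilkinson scale fluctuation bounds for a generalized class of lattice growth models. arXiv:2612.24334.
\bibitem{KQ} A. Krishnan and J. Quastel. Tracy-Widom fluctuations for perturbations of the log-gamma polymer in intermediate disorder. \emph{Ann. Appl. Probab.} 28, 2018.
\bibitem{Kr} J. Krug. Kinetic roughening by exceptional fluctuations. \emph{J. Physique I} 1, 1991.
\bibitem{MSZ} J. B. Martin, A. Sly and L. Zhang. Convergence of the environment seen from geodesics in exponential last-passage percolation. Preprint, 2021.
\bibitem{MT} S. P. Meyn and R. L. Tweedie. \emph{Markov Chains and Stochastic Stability}. Springer, 1993.
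\bibitem{Ra} J. Ransford. Universality of directed polymers in the intermediate disorder regime. arXiv:2304.04871.
\bibitem{SZ} A.-S. Sznitman and M. Zerner. A law of large numbers for random walks in random environment. \emph{Ann. Probab.} 27, 1999.
\bibitem{Ta} M. Talagrand. Concentration of measure and isoperimetric inequalities in product spaces. \emph{Publ. Math. IH\'ES} 81, 1995.
\bibitem{Zh} Y.-C. Zhang. Non-universal roughening of kinetic self-affine interfaces. \emph{J. Physique} 51, 1990.
\end{thebibliography}

\end{document}
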